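\documentclass[11pt,a4paper]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cP}{{\mathcal P}}
\DeclareMathOperator{\tr}{tr}
\let\wh=\widehat

\begin{document}

\title{The Fredholm determinant of the Fourier transform\\
on arbitrary sets of finite measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $S$ and $\Sigma$ be measurable subsets of $\RR^d$ and let
$N=|S||\Sigma|$. We prove that the Fredholm determinant of the Fourier
transform truncated to $S$ and $\Sigma$ is at least
$\exp(-C(N+N^{1+1/d}))$, where $C$ depends only on $d$. The exponent
cannot be lowered. We also prove that Nazarov's inequality holds with
its conjectured constant $\exp(CN^{1/d})$ on a subspace whose
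codimension is an arbitrarily small fraction of $N$, and we obtain the
optimal order of the lower bound for hole probabilities of all
determinantal processes with a translation invariant Hermitian kernel.
These results follow from one estimate, valid for every eigenvalue. The
conjecture for the first eigenvalue alone is not settled.
\end{abstract}

\begin{footnotesize}
\begin{quote}
keywords: Fourier transform; Sonine spaces; Fredholm determinants;
Uncertainty principle; Determinantal processes.
\end{quote}
\end{footnotesize}

\setlength{\parskip}{6pt}

\section{Introduction}

The Fourier transform on $\RR^d$ is
$\wh f(\xi)=\int f(x)e^{-2\pi i x\cdot\xi}\,dx$. Two measurable sets $S$
and $\Sigma$ of finite measure are given. We write $P_S$ for
multiplication by the indicator function of $S$, and $Q_\Sigma$ for the
projection on the functions with spectrum in $\Sigma$. The operator
$Q_\Sigma P_S$ is Hilbert--Schmidt, and the eigenvalues
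$\lambda_1\geq\lambda_2\geq\dots\geq0$ of $P_SQ_\Sigma P_S$ satisfy
\begin{equation}\label{eq:trace}
 \sum_k\lambda_k=N,\qquad N=|S|\,|\Sigma|\;.
\end{equation}
Our object is the determinant
\begin{equation}
 D(S,\Sigma)=\det(1-P_SQ_\Sigma P_S)=\prod_k(1-\lambda_k)\;.
\end{equation}

The functions which vanish on $S$, and whose transforms vanish on
$\Sigma$, form the Sonine space of the pair. To project on it one must
invert $1-P_SQ_\Sigma P_S$. When the sets are intervals, Burnol
\cite{cras} showed that the Sonine spaces are governed by Dirac systems
whose potentials are built from such determinants. In \cite{burnol} he
explained the case of the kernel $J_0(2\sqrt{xy})$ through the causality
of the Klein--Gordon equation; the determinant for the interval $(0,a)$
is then just $e^{-a^2}$ \cite{hankel}. That paper ends by asking for a
comparable understanding of the Fourier transform itself, where one
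meets the determinant of the Dirichlet kernel. For two intervals it is
known that $\log D\sim-\pi^2N^2/8$ \cite{widom}. We consider here the
size of the determinant in all dimensions, and with no hypothesis on the
sets, so that neither a differential equation nor a symmetry is
available.

\begin{theorem}\label{theo:1}
There is a constant $C$, depending only on $d$, such that for all sets
$S,\Sigma\subset\RR^d$ of finite measure
\[ D(S,\Sigma)\geq\exp\bigl(-C(N+N^{1+1/d})\bigr)\;. \]
There are pairs of cubes with $N$ arbitrarily large and
$D(S,\Sigma)\leq\exp(-N^{1+1/d}/C)$.
\end{theorem}

That $D(S,\Sigma)$ is not zero is the theorem of Benedicks
\cite{benedicks} and of Amrein and Berthier \cite{ab}. Let
\begin{equation}
 q_{S,\Sigma}(f)=\int_{\RR^d\setminus S}|f|^2\,dx+
 \int_{\RR^d\setminus\Sigma}|\wh f|^2\,d\xi\;.
\end{equation}
Nazarov \cite{nazarov} proved that for $d=1$, with an absolute constant
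$C$ and for all $f\in L^2$,
\begin{equation}\label{eq:nazarov}
 \|f\|^2\leq Ce^{CN}q_{S,\Sigma}(f)\;.
\end{equation}
Jaming \cite{jaming} extended \eqref{eq:nazarov} to every dimension. He
showed that $N$ may be replaced by $|S|^{1/d}$ times the mean width of
$\Sigma$, and he recorded the expectation that it may always be replaced
by $N^{1/d}$, which is what Gaussians and balls suggest. We call this
the Nazarov--Jaming conjecture. For general sets we know of no published
improvement of the exponent $N$. That exponent gives only
$D\geq\exp(-CN^2)$ for $N\geq1$, whereas Theorem \ref{theo:1} is the
bound which the conjecture predicts. We can also prove the conjectured
inequality itself, after imposing a small number of linear conditions:

\begin{theorem}\label{theo:2}
Let $N\geq1$ and $0<\varepsilon\leq1$. There is a closed subspace of
$L^2(\RR^d)$ of codimension at most $\varepsilon N$ on which
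\[ \|f\|^2\leq\exp\bigl(C\varepsilon^{-1/2}N^{1/d}\bigr)\,
   q_{S,\Sigma}(f)\;, \]
with $C$ depending only on $d$. For each sufficiently small
$\varepsilon$ the power $N^{1/d}$ is optimal.
\end{theorem}

The number $D(S,\Sigma)$ is also the probability that a free Fermi gas
with Fermi sea $\Sigma$ has no particle in $S$. For two balls, the decay
$\exp(-cR^{d+1})$ in the radius of $S$ was predicted by Torquato,
Scardicchio and Zachary \cite{tsz} and derived by Gouraud, Le~Doussal
and Schehr \cite{gls}. More generally, each integrable function $\chi$
with $0\leq\chi\leq1$ defines a determinantal point process on $\RR^d$,
whose kernel is that of the Fourier multiplier $\chi$. Every translation
invariant Hermitian determinantal kernel is of this form
\cite{soshnikov}. Up to the constant in the exponent, no choice of
kernel or of shape makes holes rarer than they are for two balls:

\begin{theorem}\label{theo:3}
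For any such process, and any measurable set $S$ containing on average
$n<\infty$ points, the probability that $S$ contains no point is at
least $\exp(-C(n+n^{1+1/d}))$. The constant depends only on $d$.
\end{theorem}

For a large disc in the plane this is $\exp(-CR^3)$. So these processes
never reach the rate $\exp(-cR^4)$ of the Ginibre ensemble, whose kernel
is invariant only up to a phase. Ghosh and Nishry \cite{gn} ask whether
some natural invariant planar process has a faster rate than Ginibre;
none of the present class does.

The three theorems are consequences of an estimate for the individual
eigenvalues, which is our main result.

\begin{theorem}\label{theo:4}
Let $d\geq1$, $0<\theta\leq\frac12$ and $\theta\geq\frac12-\frac1d$.
There is a constant $C=C(d,\theta)$ such that for all sets
$S,\Sigma\subset\RR^d$ of finite measure and all $k\geq1$
\begin{equation}\label{eq:main}
 \log\frac1{1-\lambda_k}\leq
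 C\Bigl(1+N^{1/d}\Bigl(\frac Nk\Bigr)^{\theta}\Bigr)\;.
\end{equation}
In particular, for $d\geq3$,
\[ 1-\lambda_k\geq e^{-C}\exp\bigl(-CN^{1/2}\,k^{1/d-1/2}\bigr)\;. \]
\end{theorem}

The Nazarov--Jaming conjecture is the assertion that $\theta=0$ is
allowed. We do not prove this. At $k=1$ and for $d\geq3$, Theorem
\ref{theo:4} only lowers the exponent in \eqref{eq:nazarov} from $N$ to
$N^{1/2}$.

Much of the recent work on the $\lambda_k$ goes in the opposite
direction. It shows that most of the first $N$ eigenvalues are close to
$1$, and it needs some regularity of the boundaries; see
\cite{kulikov,him}. When $d=1$ and $\Sigma$ is an interval, Abreu and
Speckbacher \cite{as} have shown that $\lambda_1$ is largest when $S$ is
an interval too.

The proof is an induction on the dimension which starts from
\eqref{eq:nazarov}. We write $\RR^d=\RR^a\times\RR^b$, we slice $S$
along the first factor and $\Sigma$ along the second, and we remove the
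slices of both sets in increasing order of size. Once the thin slices of
one set are gone, that set has a small projection, and the theorem in
lower dimension then applies to the thin slices of the other set. The
difficulty is that the slices may occupy arbitrarily many scales. We
show that a whole range of scales can be removed in one step, at a price
paid in codimension and not in the size of the constant. This rests on a
sampling lemma (Section \ref{sec:sampling}) and on a random
periodization, in the manner of Benedicks and Nazarov, with a lattice
adapted to the part being removed (Section \ref{sec:removal}). The
losses are then added up by means of determinants (Section
\ref{sec:sum}).

\section{Eigenvalues and subspaces}

From now on $d$ and $\theta$ are fixed, and
\[ \gamma=\frac1\theta\geq2,\qquad \delta=\frac1{10d}\;. \]
The letter $C$ denotes constants depending only on $d$ and $\theta$,
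which may change from line to line. Let us write $P$, $Q$, $q$ for
$P_S$, $Q_\Sigma$, $q_{S,\Sigma}$.

The decomposition $f-QPf=(1-Q)f+Q(1-P)f$ is orthogonal, so
$\|f-QPf\|^2\leq q(f)$. If $f$ is perpendicular to the first $k-1$
eigenfunctions of $PQP$ then $\|QPf\|\leq\sqrt{\lambda_k}\,\|f\|$.
Hence
\begin{equation}\label{eq:codim}
 (1-\lambda_k)^2\|f\|^2\leq4\,q(f)\quad
 \text{on a closed subspace of codimension at most }k-1\;.
\end{equation}
In the other direction, $QPQ$ has the same non-zero eigenvalues as
$PQP$. If $\lambda_k>0$, its first $k$ eigenfunctions show that
\begin{equation}\label{eq:dim}
 q(f)\leq(1-\lambda_k)\|f\|^2\quad\text{on a subspace of dimension }k\;.
\end{equation}

By \eqref{eq:trace} we have $\lambda_k\leq N/k$, so \eqref{eq:main}
needs a proof only for $k\leq2N$. In that range, and for $d=1$, it
follows from \eqref{eq:nazarov} and \eqref{eq:dim}. Until the end of
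Section \ref{sec:sum} we assume that $d\geq2$ and that Theorem
\ref{theo:4} holds, with the same $\theta$, in every dimension $a<d$.
This value of $\theta$ is admissible in those dimensions.

The induction hypothesis will be used in the following form. Let
$E,B\subset\RR^a$ with $|E||B|\leq n$, and let $\sigma>0$. Then
\begin{equation}\label{eq:hyp}
 \|F\|^2\leq Ce^{\sigma}q_{E,B}(F)\quad
 \text{on a subspace of codimension at most }
 Cn\Bigl(\frac{n^{1/a}}\sigma\Bigr)^{\gamma}\;.
\end{equation}
Indeed, if $C_0$ is the constant of \eqref{eq:main} in dimension $a$, we
apply \eqref{eq:codim} with $k$ the least positive integer not smaller
than $n(2C_0n^{1/a}/\sigma)^\gamma$. Bounds on codimensions are real
numbers; a bound smaller than $1$ means that no condition is imposed.

\section{Sampling a family of slices}\label{sec:sampling}

The inequality \eqref{eq:hyp} will be applied to a continuum of slices,
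and each slice has its own exceptional subspace. The next lemma limits
the combined effect of these subspaces. One should think of $U_yz$ and
$G_yz$ as the slices at height $y$ of two nearly equal functions, the
first with small support and the second with small spectrum.

\begin{lemma}\label{lem:sampling}
Let $1\leq a<d$, let $k,m\geq1$ be integers and let $\ell,K,\epsilon>0$.
Let $(Y,\pi)$ be a probability space and let
$U_y,G_y:\CC^k\to L^2(\RR^a)$ be linear maps depending measurably on
$y\in Y$. Write $\wh{G_yz}(\xi)=\varphi_{\xi,y}(z)$, with jointly
measurable linear forms $\varphi_{\xi,y}$. Assume:
\begin{enumerate}
\item[(i)] $\tr U_y^*U_y=1$ for all $y$, and
 $\int U_y^*U_y\,d\pi\leq\frac4k$ as a matrix;
\item[(ii)] $\|U_y-G_y\|^2\leq\epsilon$, and the functions $U_yz$ vanish
 outside a set $E_y$ with $|E_y|\leq\ell$;
\item[(iii)] for almost every $\xi$ the forms $\varphi_{\xi,y}$,
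 $y\in Y$, span a space of dimension at most $h(\xi)$, and
 \[ \ell\int\min(h(\xi),2^nm)\,d\xi\leq2^{2\delta n}K
    \qquad(n=0,1,2,\dots)\;. \]
\end{enumerate}
Put $K'=0$ if $\ell\,|\{h>0\}|\leq K/m$, and $K'=K$ otherwise. Then for
each $\sigma>0$ at least one of the following inequalities holds:
\begin{subequations}
\begin{align}
 \log\frac1\epsilon&\leq C\bigl(\sigma+\log^2(2km)\bigr)\;,
 \label{eq:alt1}\\
 k&\leq CK'+CK\Bigl(\frac{(K/m)^{1/a}}\sigma\Bigr)^\gamma\;.
 \label{eq:alt2}
\end{align}
\end{subequations}
\end{lemma}

The rest of this section is the proof. We abbreviate
$X=K((K/m)^{1/a}/\sigma)^\gamma$. A \emph{sample} is a finite sequence
$y_1,\dots,y_M$ of points of $Y$. We say that it has \emph{type}
$(R,\Lambda)$ if
\[ \sum_{\nu=1}^M\|G_{y_\nu}z\|^2\leq\Lambda|z|^2 \]
on a subspace of $\CC^k$ of codimension at most $R$. We shall construct
samples of sizes $M_n=2^nm$ with controlled types. By (ii), the integral
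of $|G_yz|^2$ outside $E_y$ is at most $\epsilon|z|^2$.

\emph{The first sample.} We claim that every sample of size $m$ has type
$(R_0,\Lambda_0)$, with
\begin{equation}\label{eq:start}
 R_0=C(K'+X),\qquad\Lambda_0=Cme^\sigma\epsilon\geq\epsilon\;.
\end{equation}
If $K'=0$, each $G_yz$ has its spectrum in $B=\{h>0\}$, and
$|E_y||B|\leq K/m$. It suffices to apply \eqref{eq:hyp} at each of the
$m$ points.

If $K'=K$, consider $F=(G_{y_\nu}z)_{\nu\leq m}$ in $L^2(\RR^a;\CC^m)$.
Let $\Pi(\xi)$ be the orthogonal projection of $\CC^m$ on the range of
$z\mapsto(\varphi_{\xi,y_\nu}(z))_\nu$. Its rank is at most
$\min(h(\xi),m)$. Let $\mathbf Q$ be the Fourier multiplier $\Pi$, so
that $\mathbf QF=F$, and let $\mathbf P$ be the direct sum of the
$P_{E_{y_\nu}}$. Then
\[ \|\mathbf P\mathbf Q\|_{HS}^2=\sum_\nu|E_{y_\nu}|
   \int\Pi(\xi)_{\nu\nu}\,d\xi\leq\ell\int\min(h,m)\,d\xi\leq K\;. \]
At most $2K$ squared singular values of $\mathbf P\mathbf Q$ exceed
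$\frac12$. After at most $2K$ linear conditions on $z$ we therefore have
$\|\mathbf PF\|^2\leq\frac12\|F\|^2$, and so
$\|F\|^2\leq2\|(1-\mathbf P)F\|^2\leq2m\epsilon|z|^2$. This proves
\eqref{eq:start}.

\emph{Most frequencies of a new slice are controlled by a random
sample.} Given a sample $y_1,\dots,y_M$ and a further point $y$, let
$B(y)$ be the set of $\xi$ for which the inequality
\begin{equation}\label{eq:dominate}
 |\varphi_{\xi,y}(z)|^2\leq\sum_{\nu=1}^M|\varphi_{\xi,y_\nu}(z)|^2
 \qquad\text{for all }z\in\CC^k
\end{equation}
fails. We estimate $|B(y)|$ by a counting argument familiar from
randomized linear algebra (see \cite{clmmps}). Consider $M+1$ linear
forms $\varphi_0,\dots,\varphi_M$ spanning a space of dimension at most
$h$. The numbers
\[ \sup_z\frac{|\varphi_\nu(z)|^2}
   {|\varphi_0(z)|^2+\dots+|\varphi_M(z)|^2}\qquad(0/0=0) \]
are the diagonal entries of the orthogonal projection of $\CC^{M+1}$ on
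the range of $(\varphi_0,\dots,\varphi_M)$. Their sum is at most $h$, so
at most $2h$ of them exceed $\frac12$. Each remaining form is dominated
by the others in the sense of \eqref{eq:dominate}. Thus, if
$y,y_1,\dots,y_M$ are independent with any common law, symmetry gives
\begin{equation}\label{eq:prob}
 \text{Prob}\,(\xi\in B(y))\leq\frac2M\min(h(\xi),M)\;.
\end{equation}

We now define sets $Y=Y_0\supset Y_1\supset\cdots$ with
$\pi(Y_n)\geq\frac12$, and in each $Y_n$ a sample of size $M_n$. Suppose
$Y_n$ is known. We use \eqref{eq:prob} for the law $\pi$ conditioned on
$Y_n$, and we integrate in $\xi$. By (iii) there is a sample of size
$M_n$ in $Y_n$, which we call the $n$-th sample, whose sets $B_n(y)$
satisfy
\[ \int_{Y_n}\ell\,|B_n(y)|\,d\pi(y)\leq\frac{2\cdot2^{2\delta n}K}{M_n}\;. \]
With $C_1=4\sum_{n\geq0}2^{-\delta n}$ we put
\[ N_n=\frac{C_12^{3\delta n}K}{M_n},\qquad
   Y_{n+1}=\{y\in Y_n:\ \ell\,|B_n(y)|\leq N_n\}\;. \]
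Then $\pi(Y_n\setminus Y_{n+1})\leq2\cdot2^{-\delta n}/C_1$, and these
losses add up to at most $\frac12$, as required.

\emph{From one sample to the next.} Suppose that the $n$-th sample has
type $(R_n,\Lambda_n)$ with $\Lambda_n\geq\epsilon$. For $z$ in the
corresponding subspace and $y\in Y_{n+1}$, integration of
\eqref{eq:dominate} outside $B_n(y)$ gives
\[ q_{E_y,B_n(y)}(G_yz)\leq(\epsilon+\Lambda_n)|z|^2\leq2\Lambda_n|z|^2\;. \]
We have $|E_y||B_n(y)|\leq N_n$, and we apply \eqref{eq:hyp} with
$\sigma_n=2^{-\delta n}\sigma$ in place of $\sigma$. It follows that
\emph{every} sample in $Y_{n+1}$ of size at most $2M_n$ has type
$(R_{n+1},\Lambda_{n+1})$, where
\[ R_{n+1}=R_n+CM_nN_n\Bigl(\frac{N_n^{1/a}}{\sigma_n}\Bigr)^\gamma,
   \qquad\Lambda_{n+1}=CM_ne^{\sigma_n}\Lambda_n\;. \]
This applies in particular to the $(n+1)$-th sample. The increment
$R_{n+1}-R_n$ is at most $CX2^{-\kappa n}$, with
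\[ \kappa=\gamma\Bigl(\frac{1-3\delta}a-\delta\Bigr)-3\delta>0\;. \]
So $R_n\leq C(K'+X)$ for all $n$.

Let now $n\geq0$ be the first index with $2M_n\geq k$. Then
$n\leq\log_2k$ and $M_n\leq km$, and the $\sigma_n$ have sum at most
$C\sigma$. We conclude that every sample of size $k$ in $Y_{n+1}$ has
type $(R,\Lambda)$ with
\begin{equation}\label{eq:type}
 R=C(K'+X),\qquad
 \Lambda=\epsilon\exp\bigl(C(\sigma+\log^2(2km))\bigr)\;.
\end{equation}

\emph{A sample of size $k$ sees many dimensions.} Draw $y_1,\dots,y_k$
independently from $\pi$ conditioned on $Y_{n+1}$, and let
$\Gamma=\sum_\nu U_{y_\nu}^*U_{y_\nu}$. By (i), $\tr\Gamma=k$, and the
mean of each term has trace $1$ and norm at most $8/k$. The mean of
$\tr\Gamma^2$ is thus at most $k+k^2\cdot8/k=9k$. Fix a sample with
$\tr\Gamma^2\leq9k$. The eigenvalues of $\Gamma$ which are at least
$\frac12$ have sum at least $k/2$, so by Cauchy--Schwarz there are at
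least $k/36$ of them. On the span of their eigenvectors
\[ \sum_\nu\|G_{y_\nu}z\|^2\geq\frac12\sum_\nu\|U_{y_\nu}z\|^2
   -k\epsilon|z|^2\geq\Bigl(\frac14-k\epsilon\Bigr)|z|^2\;. \]
Comparison with \eqref{eq:type} shows that either
$\Lambda+k\epsilon\geq\frac14$ or $R\geq k/36$. The first gives
\eqref{eq:alt1} and the second gives \eqref{eq:alt2}. Lemma
\ref{lem:sampling} is proved.

\section{The scales of a pair of sets}\label{sec:scales}

If $S$ and $\Sigma$ are approximated in measure, $Q_\Sigma P_S$ is
approximated in Hilbert--Schmidt norm and each $\lambda_k$ converges. So
it is enough to prove \eqref{eq:main} when both sets are non-empty
finite unions of bounded half-open boxes with sides parallel to the
axes. After a dilation we may also suppose that $|S|=|\Sigma|=\sqrt N$.

Fix $a,b\geq1$ with $a+b=d$, and let $\alpha=a/d$, $\beta=b/d$. Points
of $\RR^a\times\RR^b$ are written $(x,y)$, and frequencies $(\xi,\eta)$.
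We slice the two sets in complementary directions:
\[ s(y)=|\{x:(x,y)\in S\}|,\qquad
   r(\xi)=|\{\eta:(\xi,\eta)\in\Sigma\}|\;. \]

\begin{lemma}\label{lem:weights}
There are numbers $w_j>0$, $j\in\ZZ$, with $w_{j\pm1}\leq2^\delta w_j$
and $\sum_jw_j\leq C\sqrt N$, such that for all $j$
\begin{equation}\label{eq:weights}
 |\{s>2^jw_j^\alpha\}|\leq2^{-j}w_j^\beta,\qquad
 |\{r>2^jw_j^\beta\}|\leq2^{-j}w_j^\alpha\;.
\end{equation}
\end{lemma}

To see this, note that the inequality
$|\{s>2^jw^\alpha\}|\leq2^{-j}w^\beta$ holds for large $w$ and persists
when $w$ increases. Let $c_j$ be the infimum of the $w>0$ for which it
holds. If $c_j>0$ it fails for $w=c_j/2$. The rectangle
\[ 2^{j-1}w^\alpha<t<2^jw^\alpha,\qquad2^{-j-1}w^\beta<u<2^{-j}w^\beta \]
then lies in the region $t>0$, $0<u<|\{s>t\}|$, whose area is $|S|$. The
rectangle has area $c_j/8$. On it $t^\beta u^{-\alpha}$ lies strictly
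between $2^{j-\beta}$ and $2^{j+\alpha}$, so the rectangles belonging to
different $j$ are disjoint. Hence $\sum c_j\leq8|S|$. The $c_j$ are not
all zero, since $|S|>0$. We define $c_j'$ in the same way from $r$, with
$\alpha$ and $\beta$ exchanged, and
$w_j=2\sum_i2^{-\delta|i-j|}(c_i+c_i')$ has all the stated properties.

The sets
\[ S_j=\{(x,y)\in S:\ s(y)>2^jw_j^\alpha\},\qquad
   \Sigma_j=\{(\xi,\eta)\in\Sigma:\ r(\xi)>2^jw_j^\beta\} \]
decrease as $j$ increases. By \eqref{eq:weights},
\begin{equation}\label{eq:mass}
 |S_{j-1}\setminus S_j|\leq4w_j,\qquad
 |\Sigma_{j-1}\setminus\Sigma_j|\leq4w_j\;.
\end{equation}
The forms $q_j=q_{S_j,\Sigma_j}$ increase with $j$. They are positive
definite, because a non-zero function and its transform cannot both have
bounded support. As $s$ and $r$ take finitely many values, there are
$j_0<j_1$ with
\begin{equation}\label{eq:ends}
 q_{j_0}=q_{S,\Sigma},\qquad q_{j_1}(f)=2\|f\|^2\;.
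\end{equation}

For an interval of integers $I=\{i+1,\dots,j\}$ we define its weight
$w(I)=w_{i+1}+\dots+w_j$, and
\[ \mu_k(I)=\sup_{\dim V=k}\ \min_{0\neq f\in V}\frac{q_j(f)}{q_i(f)}\;. \]
This number is the cost of removing the scales in $I$ from both sets,
when $k-1$ dimensions may be disregarded.

\section{Periodization and the removal of a range of
scales}\label{sec:removal}

\begin{lemma}\label{lem:removal}
There is $c\in(0,1]$, depending only on $d$ and $\theta$, such that for
all $k\geq1$:
\begin{enumerate}
\item[(a)] if $w(I)\leq c\sqrt k$, then $\log\mu_k(I)\leq Ck^{1/d}$;
\item[(b)] if $I=\{j\}$ and $w_j>c\sqrt k$, then
 $\log\mu_k(I)\leq Cw_j^{2/d}(w_j^2/k)^\theta$.
\end{enumerate}
\end{lemma}

The point of (a) is that the number of scales in $I$ plays no role. We
treat the two cases together. Let $I=\{i+1,\dots,j\}$, and put
$W=c\sqrt k$ in case (a) and $W=w_j$ in case (b). Thus
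$W\geq w(I)\geq w_j$. The constant $c$ is chosen near the end, and the
constants met before then do not depend on it.

Suppose that $q_j\geq(1+e^\tau)q_i$ on a space $V$ of dimension $k$. We
have to bound $\tau$. With $S'=S_i\setminus S_j$ and
$\Sigma'=\Sigma_i\setminus\Sigma_j$,
\[ q_j(f)-q_i(f)=\|P_{S'}f\|^2+\|Q_{\Sigma'}f\|^2\;. \]
Take a basis $f_1,\dots,f_k$ of $V$ which is orthonormal for this form.
Then $q_i(f_\nu)\leq e^{-\tau}$, and one of the two terms has trace at
least $k/2$. The whole construction is symmetric under the Fourier
transform, which exchanges the two sets (up to a reflection) and
exchanges $a$ with $b$. So we may assume that
\begin{equation}\label{eq:half}
 \sum_\nu\|P_{S'}f_\nu\|^2\geq\frac k2\;.
\end{equation}
The Gram matrix of the $P_{S'}f_\nu$ is at most the identity.

\emph{Choice of a lattice.} Put $\ell=2^jW^\alpha$ and
$p=2^{-j}W^\beta$, so that $\ell p=W$. The set $S_j$ lies over
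$A=\{y:s(y)>2^jw_j^\alpha\}$, and $|A|\leq p$. The set $S'$ lies over
the complement of $A$. Its slices $S'_y\subset\RR^a$ have measures
$s'(y)\leq\ell$, and $\int s'\leq4\ell p$ by \eqref{eq:mass}.

Let $L=t\rho\ZZ^b$, with $t$ uniform in $[t_0,2t_0]$ and $\rho$ a
uniform rotation. The lattice averaging lemma (\cite{nazarov} for $b=1$,
\cite[Lemma 2.1]{jaming} in general) states that for $\psi\geq0$ the
mean of $\sum_{0\neq\zeta\in L}\psi(\zeta)$ is at most
$C_bt_0^{-b}\int\psi$. We take $t_0^b=15C_bp$. Call $y\in\RR^b$
\emph{good} if
\[ (y+L)\cap A=\emptyset\qquad\text{and}\qquad
   \sum_{\zeta\in L}s'(y+\zeta)\leq2\ell\;. \]
This property is $L$-periodic. A given $y\notin A$ fails to be good with
probability at most $C_bt_0^{-b}(p+4p)=\frac13$. By \eqref{eq:half} we
can therefore fix $L$ so that
\begin{equation}\label{eq:third}
 \sum_\nu\int_{S'\cap\{y\text{ good}\}}|f_\nu|^2\,dx\,dy\geq\frac k3\;.
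\end{equation}
Its covolume $v$ is at most $Cp$. Let $\Omega$ be a fundamental domain
of $L$, and let $L^*$ be the dual lattice.

Since $S$ is bounded, there is a linear map $T:\RR^b\to\RR^a$ such that,
for each $y$, the sets $S'_{y+\zeta}-T\zeta$, $\zeta\in L$, are pairwise
disjoint. Indeed it suffices that $|T\zeta|$ exceed the diameter of $S$
for the finitely many non-zero $\zeta\in L$ which are not longer than
this diameter, and a large multiple of a generic map does this. We call
$E_y$ the union of these sets. For good $y$ we have $|E_y|\leq2\ell$.

\emph{Periodization.} For $\omega\in\RR^b/L^*$ define
\[ Z_\omega f(x,y)=\sum_{\zeta\in L}f(x+T\zeta,y+\zeta)\,
   e^{-2\pi i\omega\cdot\zeta}\qquad(x\in\RR^a,\ y\in\Omega)\;. \]
The series converges in $L^2$ of all the variables, and the mean over
$\omega$ of $\|Z_\omega f\|^2_{L^2(\RR^a\times\Omega)}$ is $\|f\|^2$. We
apply this to
\[ u_\nu=P_{S_i}f_\nu,\qquad g_\nu=Q_{\Sigma_i}f_\nu,\qquad
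   \|u_\nu-g_\nu\|^2\leq2q_i(f_\nu)\leq2e^{-\tau}\;. \]

For good $y$ the function $Z_\omega u_\nu(\cdot,y)$ vanishes outside
$E_y$, and the terms of its series have disjoint supports. So, for every
$\omega$, the Gram matrix of the $Z_\omega u_\nu$ over the good
$y\in\Omega$ is the Gram matrix of the $f_\nu$ over
$S'\cap\{y\text{ good}\}$. It is at most the identity, and by
\eqref{eq:third} its trace is at least $k/3$.

By Poisson's formula, the Fourier transform in $x$ of $Z_\omega g_\nu$
is, almost everywhere,
\begin{equation}\label{eq:poisson}
 \frac1v\sum_{\eta\in\omega-T^t\xi+L^*}\wh g_\nu(\xi,\eta)\,
 e^{2\pi i\eta\cdot y}\;.
\end{equation}
We take this formula as its definition for every $y$. Let $h(\xi)$ be
the number of $\eta\in\omega-T^t\xi+L^*$ with $(\xi,\eta)\in\Sigma_i$.
For fixed $\xi$, the $k$ functions of $y$ given by \eqref{eq:poisson}
are combinations of the same $h(\xi)$ exponentials. The mean of $h(\xi)$
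over $\omega$ is $v$ times the measure of the slice of $\Sigma_i$ at
$\xi$.

Let $m$ be the least integer not smaller than $W^{2\beta}$, and let
$n\geq0$. We bound $\min(h,2^nm)$ by $2^nm$ on the projection of
$\Sigma_{j+n}$, and by $h$ elsewhere. We use \eqref{eq:weights},
\eqref{eq:mass} and $w_{j+n}\leq2^{\delta n}W$. The mean over $\omega$
of $\ell\int\min(h,2^nm)\,d\xi$ is then at most
\begin{align*}
 \ell v\,|\Sigma_i\setminus\Sigma_{j+n}|
 +\ell\,2^nm\,2^{-j-n}w_{j+n}^\alpha
 &\leq CW\bigl(w(I)+w_{j+1}+\dots+w_{j+n}\bigr)
   +2^{\delta n}mW^{2\alpha}\\
 &\leq C2^{\delta n}mW^{2\alpha}\;,
\end{align*}
because $W^2\leq mW^{2\alpha}$. We multiply by $2^{-2\delta n}$, sum
over $n$, and apply Markov's inequality twice. This yields a constant
$C_2\geq8$ and a value of $\omega$, fixed from now on, such that with
$K=C_2mW^{2\alpha}$
\begin{equation}\label{eq:omega}
 2\ell\int\min(h,2^nm)\,d\xi\leq2^{2\delta n}K\quad(n\geq0),\qquad
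 \sum_\nu\|Z_\omega(u_\nu-g_\nu)\|^2\leq6ke^{-\tau}\;.
\end{equation}
In case (b) we know more. There $h$ vanishes outside the projection of
$\Sigma_{j-1}$, so by \eqref{eq:weights}
\begin{equation}\label{eq:caseb}
 2\ell\,|\{h>0\}|\leq8W^{2\alpha}\leq K/m\;.
\end{equation}

\emph{Application of the sampling lemma.} Put $\epsilon=72e^{-\tau}$ and
$e(y)=\sum_\nu\|Z_\omega u_\nu(\cdot,y)\|^2$. Let $Y$ be the set of good
$y\in\Omega$ with
\[ e(y)>0,\qquad
   \sum_\nu\|Z_\omega(u_\nu-g_\nu)(\cdot,y)\|^2\leq\epsilon\,e(y)\;. \]
By \eqref{eq:omega}, the other good $y$ contribute at most $k/12$ to the
integral of $e$. So $\int_Ye\geq k/4$. Let $\pi$ be the probability on
$Y$ with density proportional to $e$, and let
\[ U_yz=e(y)^{-1/2}\sum_\nu z_\nu Z_\omega u_\nu(\cdot,y),\qquad
   G_yz=e(y)^{-1/2}\sum_\nu z_\nu Z_\omega g_\nu(\cdot,y)\;. \]
The hypotheses of Lemma \ref{lem:sampling} hold, with $2\ell$ in place
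of $\ell$. Hypothesis (i) comes from the bound on the Gram matrix, (ii)
from the definition of $Y$, and (iii) from \eqref{eq:poisson} and
\eqref{eq:omega}. Moreover $(K/m)^{1/a}\leq CW^{2/d}$. So for each
$\sigma>0$
\begin{equation}\label{eq:dich}
 \tau\leq C\bigl(\sigma+\log^2(2km)\bigr)\qquad\text{or}\qquad
 k\leq CK'+CK\Bigl(\frac{W^{2/d}}\sigma\Bigr)^\gamma\;.
\end{equation}

In case (a) we take $\sigma=k^{1/d}\geq W^{2/d}$. The second alternative
would give
\[ k\leq CK\leq C(W^2+W^{2\alpha})\leq Cc^{2/d}k\;. \]
We now fix $c$ so small that this is false. Then the first alternative
holds, and since $m\leq k$ it gives $\tau\leq Ck^{1/d}$.

In case (b) we have $K'=0$ by \eqref{eq:caseb}. Also $W>c\sqrt k\geq c$,
so that $m\leq CW^{2\beta}$ and $K\leq CW^2$. We take
$\sigma=C_3W^{2/d}(W^2/k)^\theta$. The second alternative would give
$k\leq CC_3^{-\gamma}k$, which is false for a large constant $C_3$.
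Finally $km\leq CW^4$, so $\log^2(2km)\leq CW^{2/d}\leq C\sigma$, and
the first alternative gives $\tau\leq C\sigma$.

In both cases $\sigma$ is bounded below by a positive constant, so
$\log(1+e^\tau)\leq C\sigma$ as well. Lemma \ref{lem:removal} is proved.

\section{Summation over the scales}\label{sec:sum}

The numbers $\log\mu_k(I)$ need not be subadditive in $I$, since the
disregarded dimensions accumulate. As in Horn's inequality for singular
values \cite{horn}, we pass to determinants. For $I=\{i+1,\dots,j\}$ let
\[ \Delta_k(I)=\sup_{\dim V=k}\ \log\frac{\det(q_j|_V)}{\det(q_i|_V)}\;, \]
the two determinants being taken in the same basis of $V$. This quantity
is subadditive when $I$ is cut into consecutive intervals. Diagonalizing
the two forms simultaneously on $V$, we see that
\begin{equation}\label{eq:delta}
 \Delta_1=\log\mu_1,\qquad k\log\mu_k\leq\Delta_k,\qquad
 \Delta_{4k}\leq\Delta_k+3k\log\mu_k\;.
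\end{equation}
For the last inequality, the $k$ largest of the $4k$ ratios have product
at most $e^{\Delta_k}$, and each of the others is at most $\mu_k$.

Let $J=\{j_0+1,\dots,j_1\}$, with $j_0$ and $j_1$ as in \eqref{eq:ends}.
For each power $k$ of $4$ we define a partition $\cP_k$ of $J$. Lay
half-open segments of lengths $w_j$, $j\in J$, end to end on the
positive half-line. Mark the index $j$ if its segment contains an
integer multiple of $\frac c2\sqrt k$. The members of $\cP_k$ are the
marked indices, each taken alone, and the maximal runs of unmarked
indices. A run has weight at most $\frac c2\sqrt k$. The partition
$\cP_k$ refines $\cP_{4k}$, and by Lemma \ref{lem:weights} it has at
most $C(1+\sqrt{N/k})$ members.

Let $k\leq2N$ be a power of $4$, and let $\cP$ be either $\cP_k$ or
$\cP_{4k}$. Every member of $\cP$ falls under case (a) or case (b) of
Lemma \ref{lem:removal} for this $k$. Hence
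\begin{equation}\label{eq:level}
 \sum_{I\in\cP}\log\mu_k(I)\leq C\sqrt{\frac Nk}\;k^{1/d}
 +Ck^{-\theta}\sum_jw_j^{2/d+2\theta}
 \leq CN^{1/d}\Bigl(\frac Nk\Bigr)^\theta\;.
\end{equation}
The hypothesis $\theta\geq\frac12-\frac1d$ is used here, once for each
term. The first term equals $CN^{1/d}(N/k)^{1/2-1/d}$. In the second,
the exponent $2/d+2\theta$ is at least $1$, and $\sum w_j\leq C\sqrt N$.

Put $\mathcal E_k=\sum_{I\in\cP_k}\Delta_k(I)$. From \eqref{eq:delta},
subadditivity and \eqref{eq:level} we obtain, when $1\leq k\leq2N$,
\[ \mathcal E_1\leq CN^{1/d+\theta},\qquad
   \mathcal E_{4k}\leq\mathcal E_k+3k\sum_{I\in\cP_{4k}}\log\mu_k(I)
   \leq\mathcal E_k+CN^{1/d+\theta}k^{1-\theta}\;. \]
The increments grow geometrically, so
$\mathcal E_k\leq CN^{1/d+\theta}k^{1-\theta}$ for every power
$k\leq2N$ of $4$. If $\lambda_k>0$, then \eqref{eq:dim} and
\eqref{eq:ends} give
\[ \log\frac2{1-\lambda_k}\leq\log\mu_k(J)\leq\frac{\Delta_k(J)}k
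   \leq\frac{\mathcal E_k}k\leq CN^{1/d}\Bigl(\frac Nk\Bigr)^\theta\;. \]
For any other $k\leq2N$ we use the largest power of $4$ below it, since
the $\lambda_k$ decrease. This closes the induction and establishes
Theorem \ref{theo:4}.

\section{Hole probabilities and concluding remarks}

We now deduce the first three theorems, using Theorem \ref{theo:4} with
$\theta=\frac12$. For $k>2N$ we have $\lambda_k\leq\frac12$, hence
$-\log(1-\lambda_k)\leq2\lambda_k$. So
\begin{equation}\label{eq:sumdet}
 -\log D(S,\Sigma)\leq2N+C\sum_{k\leq2N}
 \Bigl(1+N^{1/d}\sqrt{\frac Nk}\Bigr)\leq C(N+N^{1+1/d})\;,
\end{equation}
which is the inequality of Theorem \ref{theo:1}. The inequality of
Theorem \ref{theo:2} follows from \eqref{eq:codim} and \eqref{eq:main}
with $k=\lfloor\varepsilon N\rfloor+1$. For $d\geq3$ the same argument
allows $\varepsilon^{1/d-1/2}$ in place of $\varepsilon^{-1/2}$.

The optimality statements come from the Hermite functions. Let $V_n$ be
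the space of products of $e^{-\pi|x|^2}$ by polynomials of degree at
most $n$. It is invariant under the Fourier transform and has dimension
at least $n^d/d!$. By the Hermite recurrence, multiplication by a
coordinate $x_i$ maps $V_n$ into $V_{n+1}$ with squared norm at most
$(n+1)/\pi$. Hence $\|x_i^nf\|^2\leq n^n\|f\|^2$ on $V_n$. Take
$S=\Sigma=[-\sqrt{en},\sqrt{en}]^d$, so that $N=(4en)^d$. Then
\[ q_{S,\Sigma}(f)\leq2d\,e^{-n}\|f\|^2\qquad(f\in V_n)\;. \]
Every subspace of codimension smaller than $N/((4e)^dd!)$ contains a
non-zero element of $V_n$. On such a subspace the constant of Theorem
\ref{theo:2} is at least $\frac1{2d}\exp(N^{1/d}/4e)$. By
\eqref{eq:codim} we also have $(1-\lambda_k)^2\leq8de^{-n}$ for
$k\leq n^d/d!$, and so $D(S,\Sigma)\leq\exp(-N^{1+1/d}/C)$ for large
$n$. Theorems \ref{theo:1} and \ref{theo:2} are proved.

For Theorem \ref{theo:3}, let $Q_\chi$ be the Fourier multiplier $\chi$.
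The mean number of points in $S$ is $n=|S|\int\chi$, and the probability
that $S$ is empty is $\det(1-P_SQ_\chi P_S)$. This is in
\cite{soshnikov} for bounded $S$, and the general case follows by
exhaustion. Let $\lambda_k'$ be the eigenvalues of $P_SQ_\chi P_S$ in
decreasing order; their sum is $n$. Put $\Sigma=\{\chi>\frac12\}$. Then
$N\leq2n$ and $Q_\chi\leq\frac12(1+Q_\Sigma)$, so the min-max principle
gives
\[ 1-\lambda_k'\geq\tfrac12(1-\lambda_k)\;. \]
We use this and \eqref{eq:main} for $k\leq2n$, and we use
$\lambda_k'\leq\frac12$ for $k>2n$. The computation \eqref{eq:sumdet}
then applies with $n$ in place of $N$, and Theorem \ref{theo:3} follows.

Theorem \ref{theo:4} restricts the ways in which the Nazarov--Jaming
conjecture could fail. For $d\geq3$, $N\geq1$ and $t$ larger than a
constant, the number of $k$ with $1-\lambda_k\leq\exp(-tN^{1/d})$ is at
most $CNt^{-2d/(d-2)}$. A sequence of counterexamples would thus involve
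a vanishing proportion of the $N$ available dimensions, in contrast with
the example of the cubes.

The factor $(N/k)^{1/2-1/d}$ enters through \eqref{eq:level}, where we
allow about $\sqrt{N/k}$ successive ranges of scales to contribute
$k^{1/d}$ each. To settle the conjecture along these lines one would
have to show that a single function cannot profit from all these ranges
at once. The present method gives no information on that question.

Our argument also gives no value for the best constant in Theorem
\ref{theo:1}, and it does not involve a wave equation. It would be
interesting to know whether the chain of pairs $(S_j,\Sigma_j)$ has a
dynamical interpretation of the kind found in \cite{burnol} for the
chain of intervals.

\begin{thebibliography}{99}

\bibitem{as} L.~D. Abreu and M.~Speckbacher, \emph{Optimal concentration
in the Paley--Wiener space}, arXiv:2607.19192.

\bibitem{ab} W.~O. Amrein and A.~M. Berthier, \emph{On support
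properties of $L^p$-functions and their Fourier transforms}, J. Funct.
Anal. \textbf{24} (1977), 258--267.

\bibitem{benedicks} M.~Benedicks, \emph{On Fourier transforms of
functions supported on sets of finite Lebesgue measure}, J. Math. Anal.
Appl. \textbf{106} (1985), 180--183.

\bibitem{cras} J.-F. Burnol, \emph{Des \'equations de Dirac et de
Schr\"odinger pour la transformation de Fourier}, C. R. Math. Acad. Sci.
Paris \textbf{336} (2003), 919--924.

\bibitem{burnol} J.-F. Burnol, \emph{Spacetime causality in the study of
the Hankel transform}, Ann. Henri Poincar\'e \textbf{7} (2006),
1013--1034.

\bibitem{hankel} J.-F. Burnol, \emph{Scattering, determinants,
hyperfunctions in relation to $\Gamma(1-s)/\Gamma(s)$},
arXiv:math/0602425.

\bibitem{clmmps} M.~B. Cohen, Y.~T. Lee, C.~Musco, C.~Musco, R.~Peng and
A.~Sidford, \emph{Uniform sampling for matrix approximation}, Proc.
Innovations in Theoretical Computer Science (2015), 181--190.

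\bibitem{gn} S.~Ghosh and A.~Nishry, \emph{Point processes, hole events,
and large deviations: random complex zeros and Coulomb gases},
arXiv:1810.03268.

\bibitem{gls} G.~Gouraud, P.~Le~Doussal and G.~Schehr, \emph{Hole
probability for noninteracting fermions in a $d$-dimensional trap},
arXiv:2104.08574.

\bibitem{horn} A.~Horn, \emph{On the singular values of a product of
completely continuous operators}, Proc. Nat. Acad. Sci. USA \textbf{36}
(1950), 374--375.

\bibitem{him} K.~Hughes, A.~Israel and A.~Mayeli, \emph{Trace bounds for
limiting operators on rough domains}, arXiv:2607.02996.

\bibitem{jaming} Ph.~Jaming, \emph{Nazarov's uncertainty principles in
higher dimension}, J. Approx. Theory \textbf{149} (2007), 30--41.

\bibitem{kulikov} A.~Kulikov, \emph{Exponential lower bound for the
eigenvalues of the time-frequency localization operator before the
plunge region}, Appl. Comput. Harmon. Anal. \textbf{71} (2024).

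\bibitem{nazarov} F.~L. Nazarov, \emph{Local estimates for exponential
polynomials and their applications to inequalities of the uncertainty
principle type}, Algebra i Analiz \textbf{5} (1993), 3--66; St.
Petersburg Math. J. \textbf{5} (1994), 663--717.

\bibitem{soshnikov} A.~Soshnikov, \emph{Determinantal random point
fields}, Russian Math. Surveys \textbf{55} (2000), 923--975.

\bibitem{tsz} S.~Torquato, A.~Scardicchio and C.~E. Zachary, \emph{Point
processes in arbitrary dimension from fermionic gases, random matrix
theory, and number theory}, arXiv:0809.0449.

\bibitem{widom} H.~Widom, \emph{The asymptotics of a continuous analogue
of orthogonal polynomials}, J. Approx. Theory \textbf{77} (1994),
51--64.

\end{thebibliography}

\end{document}
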